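\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbf R}\newcommand{\Z}{\mathbf Z}
\renewcommand{\P}{\mathrm P}\newcommand{\Q}{\mathrm Q}\newcommand{\E}{\mathrm E}
\newcommand{\1}{\mathbf 1}\newcommand{\cM}{\mathcal M}\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}\newcommand{\cK}{\mathcal K}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\title{Pathwise dependence on the initial measure\\ for the stochastic heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We ask whether $\partial_tu=\frac12\partial_x^2u+\sigma(u)\dot W$, driven by space-time white noise on the line and with $\sigma(0)=0$, generates a stochastic flow. For Lipschitz $\sigma$ the answer is no. We construct a bounded $C^1$ coefficient with bounded derivative for which no version of the solution is continuous in the initial state, even on a compact set of Schwartz functions.

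The answer becomes yes when $\sigma'$ is bounded and has a logarithmic modulus of continuity of high enough order, and in particular when it is bounded and H\"older continuous. The equation then generates a continuous flow on the space of all tempered initial measures.
\end{abstract}

\section{Introduction}

This paper concerns the equation
\begin{equation}\label{she}
\frac{\partial}{\partial t}u_t(x)=\frac12\frac{\partial^2}{\partial x^2}u_t(x)+\sigma(u_t(x))\dot W_t(x),\qquad x\in\R,
\end{equation}
in which $\dot W$ is space-time white noise and $\sigma$ is Lipschitz with $\sigma(0)=0$. Conus, Joseph, Khoshnevisan and Shiu \cite{CJKS} solved \eqref{she} for every finite initial measure. They proved that the solution is stable in mean square when that measure is smoothed, and bounded in $x$ when the measure has compact support.

These statements treat one initial measure at a time, since the solution is defined only outside a null set that depends on the measure. In order to regard \eqref{she} as a dynamical system, or to choose the initial state after seeing the noise, one needs a \emph{stochastic flow}. This is a version of the solution which, for almost every realization of the noise, is defined for all initial times and states and depends on them continuously.

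Stochastic differential equations in $\R^d$ with Lipschitz coefficients always have a flow \cite{Kunita}. So does \eqref{she} when $\sigma$ is linear \cite{AJRS,HL}. The finite-dimensional proof rests on Kolmogorov's continuity theorem, which does not apply to an infinite-dimensional set of initial states. The existence of flows for parabolic equations with nonlinear multiplicative noise is an old problem; see \cite{Flandoli,MZZ}.

We show that the Lipschitz condition does not suffice for \eqref{she}, and that the dividing line lies on the logarithmic scale just above $C^1$. For $\gamma>0$ consider the condition
\begin{equation}\tag{$H_\gamma$}
\begin{gathered}
\sigma\in C^1(\R),\qquad \sigma(0)=0,\qquad \sup|\sigma'|<\infty,\\
|\sigma'(z)-\sigma'(z')|\le \mathrm{const}\cdot\big|\log|z-z'|\big|^{-\gamma}\quad\text{when }|z-z'|\le\tfrac12 .
\end{gathered}
\end{equation}

\begin{theorem}\label{th:intro}
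If $(H_\gamma)$ holds with $\gamma\ge1100$, then \eqref{she} generates a stochastic flow on the space of tempered measures. For every $\gamma<\frac14$ there is a $\sigma$ that satisfies $(H_\gamma)$ and for which \eqref{she} has no stochastic flow, even on a compact set of nonnegative Schwartz functions.
\end{theorem}

The precise statements are Theorems \ref{th:flow} and \ref{th:noflow}.

\section{Some background material}

\subsection{White noise and mild solutions}

Let $W$ be a white noise with respect to a filtration $\{\cF_t\}$, and let $p_t(x)=(2\pi t)^{-1/2}e^{-x^2/2t}$. For an integer $m\ge1$, let $\cM_m$ be the set of signed measures $\mu$ with $\int(1+|x|)^{-m}|\mu|(dx)\le m$. It is compact and metrizable in the vague topology. The elements of $\cM=\bigcup_m\cM_m$ are the \emph{tempered measures}. Functions are regarded as densities.

For $s\ge0$ and $\mu\in\cM$ we write $u^{s,\mu}$ for the solution of
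\[
u_t(x)=(p_{t-s}*\mu)(x)+\int_{(s,t)\times\R}p_{t-r}(x-y)\sigma(u_r(y))\,W(dr\,dy).
\]
It exists, is unique, and is continuous for $t>s$ \cite{CD,CD2,CJKS}. We also start solutions from $\cF_s$-measurable functions whose moments grow at most exponentially in $x$.

The field $u_{r^2t}(rx)$ solves \eqref{she} with $r^{1/2}\sigma$ in place of $\sigma$. We may therefore assume throughout that $|\sigma'|\le1$.

\subsection{Linear equations}

Let $\xi,V,F$ be predictable, with $|\xi|\le b$ and $0\le V\le V_*$. Consider
\begin{equation}\label{lin}
\partial_tw=\tfrac12\partial_x^2w+Vw+(\xi w+F)\dot W\qquad(0<t\le1),
\end{equation}
with $w_0$ being $\cF_0$-measurable. Denote by $N$ the stochastic integral in the mild form of \eqref{lin}. The difference of two solutions $u,v$ of \eqref{she} solves \eqref{lin} with $V=F=0$ and with the \emph{secant coefficient}
\[
\xi=\int_0^1\sigma'(v+\theta(u-v))\,d\theta .
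\]
The next lemma collects familiar estimates. Its $L^k$ norms may be taken conditionally on $\cF_0$.

\begin{lemma}\label{lem:lin}
\textup{(a)} If $F=0$ and $k\ge2$, then, with $C=C(V_*)$,
\[
\|N_t(x)\|_k\le Cb\sqrt k\,t^{1/4}e^{Cb^4k^2}(p_t*|w_0|)(x).
\]
Now let $V=0$, $k\ge20$ and $b^2k\le1$.

\textup{(b)} Suppose $|w_0|\le\omega$ and $|F|\le b\omega$, where $\omega$ is nonrandom and $\log\omega$ is Lipschitz. With probability at least $1-e^{-k}$,
\[
|N_t(x)|\le Cb\sqrt k\,\omega(x)(1+|x|)^{2/k}\qquad\text{for all }t\le1,\ x\in\R .
\]
Here $C$ depends only on the Lipschitz constant of $\log\omega$.

\textup{(c)} Let $F=0$. There is an event of probability at least $1-e^{-k}$, not depending on $w_0$, on which
\[
\sup_{|x|\le1}|N_1(x)|\le Cb\sqrt k\,\sup_ze^{-|z|}|w_0(z)|.
\]
\end{lemma}

\begin{proof}
Let $H_t=p_t*\nu$ for a positive measure $\nu$. The factorization
\[
p_{t-s}(x-y)p_s(y-z)=p_t(x-z)\,p_{s(t-s)/t}\big(y-z-\tfrac st(x-z)\big)
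\]
and Minkowski's inequality give
\begin{equation}\label{bridge}
p_{t-s}^2*H_s^2\le H_t^2\,\big(t/(s(t-s))\big)^{1/2}.
\end{equation}
Iterating \eqref{bridge} as in \cite{CD}, we see that a function $n=O(H)$ with
\begin{equation}\label{gron}
n_t\le H_t+V_*\int_0^tp_{t-s}*n_s\,ds+B\Big(\int_0^tp_{t-s}^2*n_s^2\,ds\Big)^{1/2}
\end{equation}
satisfies $n\le Ce^{CB^4}H$. By the Burkholder--Davis--Gundy inequality in the form used in \cite{FK}, this iteration bounds the $L^k$ norms of the Picard iterates of \eqref{lin}, with $B=2b\sqrt k$ and $\nu=|w_0|$. Part (a) follows.

For (b) take $\nu=\omega$, so that $H\asymp\omega$ and $\|w_t(x)\|_k\le C\omega(x)$. The usual heat-kernel estimates give, for $|x-x'|\le1$,
\[
\|N_t(x)-N_{t'}(x')\|_k\le Cb\sqrt k\,\omega(x)\big(|x-x'|^{1/2}+|t-t'|^{1/4}\big).
\]
The constant in Kolmogorov's theorem is uniform in $k\ge20$. Thus the supremum of $|N|/\omega$ over $[0,1]\times[i,i+1]$ has $L^k$ norm at most $Cb\sqrt k$. Sum the $k$th moments with weights $(1+|i|)^{-2}$ and use Markov's inequality.

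For (c), let $N^z$ correspond to a point mass at $z$. The same estimates give $\|\sup_{|x|\le1}|N^z_1(x)|\|_k\le Cb\sqrt k\,e^{-2|z|}$. By the stochastic Fubini theorem, $N_1=\int N^z_1w_0(z)\,dz$. Apply Markov's inequality to $\int e^{|z|}\sup_{|x|\le1}|N_1^z(x)|\,dz$.
\end{proof}

By \eqref{bridge}, the noise that acts within time $\eta$ of the start contributes $O(\eta^{1/4})$ to $\|u^{s,\mu}_t(x)\|_2$, uniformly on $\cM_m$. Together with Gronwall's inequality, this shows that $(s,\mu)\mapsto u_t^{s,\mu}(x)\in L^2(\Omega)$ is continuous on $[0,t)\times\cM_m$.

Call a function $g$ \emph{upcrossing} if there are no $x<x'$ with $g(x)>0>g(x')$.

\begin{lemma}\label{lem:order}
Let $F=0$ and let $w_0$ be a function. Almost surely, if $w_0$ is nonnegative then so is every $w_t$, and if $w_0$ is upcrossing then so is every $w_t$.
\end{lemma}

\begin{proof}
Both properties survive pointwise limits and multiplication by a positive function. They also survive convolution with $p_t$. Indeed, if $g\le0$ to the left of $z$ and $g\ge0$ to its right, then $(p_t*g)(x)/p_t(x-z)$ is nondecreasing in $x$.

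Let $\Pi$ average over the cells $[i\lambda,(i+1)\lambda)$, and replace $\xi\dot W+V$ in \eqref{lin} by $\Pi(\xi\dot W+V)$. On each cell this is the differential of a scalar continuous semimartingale, whose drift and bracket have bounded densities. Consider the scheme which, at each time step $\tau$, multiplies by the stochastic exponentials of the increments of these semimartingales and then convolves with $p_\tau$. It preserves both properties. By the It\^o isometry and Gronwall's inequality, it converges in $L^2(\Omega)$ to the solution $w^\lambda$ of the modified equation as $\tau\downarrow0$.

The stochastic integral in that equation is $\int\xi\,\Pi[p_{t-s}(x-\cdot)w_s^\lambda]\,dW$. The operator $\Pi$ is a contraction of $L^2(\R)$ and tends strongly to the identity. Hence Gronwall's inequality gives $w^\lambda_t(x)\to w_t(x)$ in $L^2(\Omega)$ as $\lambda\downarrow0$. The assertions follow at rational points, and then everywhere by continuity.
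\end{proof}

The first assertion contains Mueller's comparison principle \cite{Mueller}, and we refer to it as \emph{comparison}. Both lemmas apply from a stopping time onward, by shifting the noise.

\section{The main results}

For a fixed initial measure, \eqref{she} is well understood \cite{CD,CD2,CJKS}. Much less is known about all initial states at once. For linear $\sigma$, Hairer and Labb\'e \cite{HL} solved the equation pathwise on the line. Alberts, Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{AJRS} obtained a flow on measures in that case, by superposition of Green's functions. For nonlinear $\sigma$, Hairer and Pardoux \cite{HP} gave a pathwise theory on the circle when $\sigma\in C^5$. In the negative direction, Skorokhod \cite{Sk} found abstract linear equations in Hilbert space that have no flow.

We know of no earlier construction of a flow for \eqref{she} on the line with nonlinear $\sigma$, however smooth. Nor do we know of an earlier example in which \eqref{she} fails to have one.

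\begin{theorem}\label{th:flow}
Assume $(H_\gamma)$ with $\gamma\ge1100$. There is a random field $\Phi_{s,t}\mu(x)$, indexed by $0\le s<t$, $\mu\in\cM$ and $x\in\R$, such that $\Phi_{s,\cdot}\mu=u^{s,\mu}$ a.s.\ for each $(s,\mu)$. On a single event of probability one:
\begin{enumerate}
\item For every $m$, the map $(s,t,x,\mu)\mapsto\Phi_{s,t}\mu(x)$ is continuous on $\{s<t\}\times\R\times\cM_m$.
\item Every $\Phi_{s,t}\mu$ has polynomial growth, and $\Phi_{t,t'}\circ\Phi_{s,t}=\Phi_{s,t'}$ for all $s<t<t'$.
\item For every compactly supported $\mu$ and all $s<t$, $\sup_xe^{|x|/2}|\Phi_{s,t}\mu(x)|<\infty$.
\end{enumerate}
\end{theorem}

Part 3 says that, for these $\sigma$, the boundedness theorem of \cite{CJKS} holds even when the measure is chosen with knowledge of the whole noise.

\begin{theorem}\label{th:noflow}
Let $0<\gamma<\frac14$. There are a bounded $\sigma$ that satisfies $(H_\gamma)$ and is smooth away from $0$, and a compact set $\cK$ of nonnegative functions in the Schwartz space, with the following property. For every $t_*>0$ and $x_*\in\R$, every version of $f\mapsto u^{0,f}_{t_*}(x_*)$ almost surely fails to be continuous on $\cK$.
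\end{theorem}

Both theorems come from counting how many solutions can be told apart at precision $e^{-\rho}$. For Theorem \ref{th:flow} we show that, locally, there are at most $\exp(\rho^7)$ of them. This is few enough for a union bound once the linearized equation has been compared with one from a much coarser family. For Theorem \ref{th:noflow} we exhibit about $\exp(\rho^2)$ solutions, and arrange that their linearizations are driven by nearly independent noises.

Several ingredients have antecedents. Covering by repeated smoothing is how Ladyzhenskaya \cite{Lady} bounds dimensions of attractors. Counting crossings is classical for deterministic parabolic equations \cite{Angenent}, and total positivity for linear $\sigma$ is studied in \cite{AJRS}. Davie \cite{Davie} uses union bounds over nets to control anticipating solutions. Li and Scheutzow \cite{LS} use rapid oscillations to turn one noise into many, and thereby destroy the global flow of a planar equation with non-Lipschitz coefficients.

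Two questions remain open. We have not optimized the number $1100$, and we expect the true threshold to be $\frac14$. Also, our example uses the whole line, so it does not decide the Lipschitz case on a bounded interval.

\section{An example}\label{sec:ex}

We define the objects in Theorem \ref{th:noflow}. Fix $\gamma\in(0,\frac14)$ and put $\kappa=(\frac14-\gamma)/3$. For integers $j\ge j_1$, where $j_1$ is large, let
\begin{gather*}
\rho=2^j,\qquad \delta=e^{-\rho},\qquad c=\delta^{1/100},\qquad \epsilon=c^2,\qquad a=\rho^{-\gamma},\\
R=10\sqrt\rho,\qquad x_j=30R,\qquad M=\lfloor\rho^{1-\kappa}\rfloor .
\end{gather*}
We attach the subscript $j$ only when it is needed. Let $\chi$ be smooth, with values in $[0,1]$, equal to $1$ on $[\frac13,3]$ and supported in $[\frac14,4]$. Set
\begin{equation}\label{sigma}
\sigma(z)=\sum_{j\ge j_1}\chi(z/c_j)\big(\epsilon_j+a_j\delta_j\sin(z/\delta_j)\big).
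\end{equation}
The terms have disjoint supports, and $|\sigma|,|\sigma'|\le1$. The $j$th term has first derivative $O(a)$ and second derivative $O(1/\delta)$. Suppose $|z-z'|=e^{-r}$. A term with $\rho\ge r/2$ contributes $O(r^{-\gamma})$ to $\sigma'(z)-\sigma'(z')$, and any other term contributes $O(e^{-r/2})$. Thus $(H_\gamma)$ holds.

Let $\mathcal G_j$ be the set of polynomials $\delta^{1/10}\sum_{i=1}^Mm_ix^i$ with integers $0\le m_i\le\delta^{-1/20}$. Then
\begin{equation}\label{card}
\log|\mathcal G_j|\ge M\rho/20 .
\end{equation}
Since $M\log\rho=o(\rho)$, each derivative of fixed order of $g\in\mathcal G_j$ is $O(\delta^{1/25})$ on $[-4R,4R]$.

Let $\psi$ be smooth, with values in $[0,1]$, equal to $1$ on $[-3,3]$ and supported in $[-4,4]$. For $g_j\in\mathcal G_j$, all but finitely many zero, define
\begin{equation}\label{data}
f(x)=\sum_{j\ge j_1}\big(c_j+g_j(x-x_j)\big)\,\psi\big((x-x_j)/R_j\big).
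\end{equation}
These terms also have disjoint supports. The functions $f$ and $f+\delta_J\psi(\cdot-x_J)$, $J\ge j_1$, form a countable bounded set of nonnegative functions in the Schwartz space. Its closure $\cK$ is therefore compact.

The mechanism is as follows. Near $x_j$, a difference much smaller than $\delta$ between two solutions is multiplied by the noise $a\cos(u/\delta)\dot W$. Different choices of $g_j$ make these noises nearly independent. The probability that one of them imitates a potential well of width $\ell$ and depth $\ell^{-2}$ is about $\exp(-a^{-2}\ell^{-3})$. When $\gamma<\frac14$, some $g_j$ achieves this with $\ell^{-2}\gg\rho$. A tiny difference arriving from $x_{j+1}$ is then amplified enough to be passed on to $x_{j-1}$. Sections \ref{sec:inst} and \ref{sec:last} make this rigorous.

\section{Preliminaries}

In this section and the next, $\sigma$ is replaced by $\beta\sigma$ with $0<\beta\le1$. The symbol $\cU$ denotes an arbitrary countable family of solutions, all defined on the time interval in question. A \emph{list} is a family of random functions with a nonrandom finite index set. This section uses only $\sigma(0)=0$ and $|\sigma'|\le1$.

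\begin{lemma}\label{lem:micro}
Let $n$ be a large integer, $A>0$ and $\beta^2\le n^{-3}$. There is a list of at most $e^{Cn^2}$ $\cF_n$-measurable functions with the following property. With probability at least $1-e^{-n^2}$, every $u\in\cU$ with $|u_0(x)|\le Ae^{|x|}$ satisfies $|u_n(x)-v(x)|\le Ae^{-n+2|x|}$, for all $x$, for some $v$ in the list.
\end{lemma}

\begin{proof}
Put $\omega_i(x)=Ae^{-i+(1+i/n)|x|}$. We build $\cF_i$-measurable lists $\mathcal V_i$ of size at most $e^{C_1ni}$ such that each $u$ as above has $|u_i-v|\le\omega_i$ for some $v\in\mathcal V_i$. Start from $\mathcal V_0=\{0\}$. Below, $\eta$ is a small absolute constant, and $L\in\eta\Z$ is approximately $C_2n$, where $C_2$ is a large absolute constant. Write $\omega=\omega_i$.

Fix $v\in\mathcal V_i$, and let $z$ range over $\eta\Z\cap[-2L,2L]$ and $\pm\infty$. Let $U$ and $U^{z,\pm}$ be the values at time $i+1$ of the solutions started at time $i$ from $v$ and from $v\pm\omega\,\mathrm{sgn}(\cdot-z)$. Put $h_z=p_1*(\omega\,\mathrm{sgn}(\cdot-z))$. Apply Lemma \ref{lem:lin}(b) with $k=(C_1+2)n^2$, noting that $\beta\sqrt k\to0$. Outside an event of probability $Cne^{-2n^2}$, we have for all $v$ and $z$
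\begin{equation}\label{steps}
|U^{z,\pm}-U\mp h_z|\le\tfrac12\eta\,\omega(x)(1+|x|)^{2/k}.
\end{equation}
On $[-L,L]$ the right side is at most $\eta\omega$.

Suppose $|u_i-v|\le\omega$, and put $w=u_{i+1}-U$. Comparison gives $U^{\infty,+}\le u_{i+1}\le U^{-\infty,+}$, and so $|w|\le C\omega(x)(1+|x|)^{2/k}$. This is at most $\omega_{i+1}(x)$ for $|x|\ge L$, provided $C_2$ is large.

We claim that
\begin{equation}\label{osc}
|w(x)-w(x')|\le C\eta\,\omega(x)\qquad\text{when }-L\le x'<x\le L,\ x-x'\le\eta .
\end{equation}
As $z$ runs through its values, $h_z(x)$ decreases in steps of size at most $C\eta\omega(x)$. Also $|h_z'|\le C\omega$. Take the smallest $z$ with $w(x)>h_z(x)+\eta\omega(x)$, or $z=\infty$ if there is none. In either case $h_z(x)\ge w(x)-C\eta\omega(x)$.

If $z=\infty$, then $u_{i+1}\ge U^{z,+}$ everywhere. Otherwise $U^{z,+}-u_{i+1}$ is negative at $x$ by \eqref{steps}, and it is upcrossing by Lemma \ref{lem:order}. It is therefore nonpositive at $x'$. In both cases
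\[
w(x')\ge h_z(x')-\eta\omega(x')\ge w(x)-C\eta\omega(x).
\]
The same argument for $-w$ and the family $U^{z,-}$ completes the proof of \eqref{osc}.

Consider the step functions that vanish off $[-L,L]$ and, on each cell $[l\eta,(l+1)\eta)$, take a value in $\eta\omega(l\eta)\Z$ of size at most $C\omega(l\eta)$. There are at most $(C/\eta)^{2L/\eta}\le e^{C_1n}$ of them; this fixes $C_1$. If $\eta$ is small, \eqref{osc} shows that $w$ is within $\omega_{i+1}$ of one of them. Let $\mathcal V_{i+1}$ consist of all sums of some $U$ and such a step function. After $n$ steps the lemma follows.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $n$ be a large integer and $\beta\le1$. There is a list of at most $\exp(n^7)$ $\cF_1$-measurable functions, vanishing off $[-3n,3n]$, with the following property. With probability at least $1-e^{-n}$, every $u\in\cU$ with $|u_t(x)|\le e^{n+|x|}$ on $[0,1]\times\R$ satisfies
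\[
|u_1-v|\le e^{-n}\ \text{ on }[-3n,3n],\qquad |u_1(x)-v(x)|\le e^{-n+2|x|}\ \text{ on }\R,
\]
for some $v$ in the list.
\end{lemma}

\begin{proof}
Let $r=(6n)^{-3}$. For each $y\in r\Z\cap[-3n,3n]$, rescale space by $r$ around $y$. Apply Lemma \ref{lem:micro} on the time interval $[1-6nr^2,1]$, with $6n$ in place of $n$ and $A=e^{4n}$. This gives $e^{Cn^2}$ functions that approximate every such $u_1$ to within $e^{2-2n}$ on $[y-r,y+r]$. There are $O(n^4)$ points $y$, so patching in all possible ways gives at most $e^{Cn^6}$ functions. Off $[-3n,3n]$ we have $e^{n+|x|}\le e^{-n+2|x|}$.
\end{proof}

\section{Finite-horizon estimates}

The next result says that, when the noise is weak, the difference of any two solutions nearly follows the heat equation. The essential point is that the additive error is exponentially small.

\begin{proposition}\label{pr:step}
Assume $(H_\gamma)$ with $\gamma\ge1100$. Fix $m$, and put $E(x)=\beta^{-m}(1+|x|)^m$. If $\beta$ is small, the following holds with probability at least $1-\exp(-\beta^{-1/10})$. Let $u,v\in\cU$ be bounded in absolute value by $E$ during $[0,1]$. Put $w=u-v$ and $D=\sup_xe^{-|x|}|w_1(x)|$. Then for $|x|\le1$,
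\begin{align*}
|w_2(x)-(p_1*w_1)(x)|&\le C\beta^{1/2}D+\exp(-\beta^{-8}),\\
\sup_{1\le t\le2}|w_t(x)|&\le CD+\exp(-\beta^{-8}).
\end{align*}
\end{proposition}

\begin{proof}
Put $n_0=\lfloor\beta^{-1/8}\rfloor$, $n_1=\lceil\beta^{-9}\rceil$, $k=\lceil\beta^{-64}\rceil$ and $\varepsilon=e^{-n_1}$. We use polynomially many (in $1/\beta$) events that fail with probability at most $e^{-n_0}$ each, and work on their intersection.

\emph{Step 1: fine models.} Let $\bar v$ range over the list of Lemma \ref{lem:cover} with $n=n_1$. Define $\bar v^\pm$ to be $\bar v\pm\varepsilon$, truncated to $[-E,E]$, on $[-3n_1,3n_1]$, and to be $\pm E$ elsewhere. Let $\mathcal A$ be the list of solutions started from these functions at time $1$.

By comparison, each $u$ as in the statement lies between two members $f^-\le f^+$ of $\mathcal A$ during $[1,2]$. Their initial values are within $2\varepsilon$ of $u_1$ on $[-3n_1,3n_1]$. Call the members that arise in this way \emph{relevant}. Comparison with the two solutions started from $\pm E$, and Lemma \ref{lem:lin}(b), show that for all $f\in\mathcal A$ and $t\in[1,2]$,
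\begin{equation}\label{outer}
|f_t(x)|\le CE(x)(1+|x|),\qquad\text{which is at most }\varepsilon e^{|x|}\text{ if }|x|\ge2n_1 .
\end{equation}

\emph{Step 2: coarse models.} For each integer $y$ with $|y|\le2n_1+1$, apply Lemma \ref{lem:cover} centered at $y$ with $n=n_0$. Let $\mathcal B_y$ be the list of solutions started at time $1$ from the resulting functions. For every relevant $f$ there is $f^0\in\mathcal B_y$ with
\[
|f_1(x)-f^0_1(x)|\le2e^{-n_0+2|x-y|}\qquad\text{for all }x .
\]
For $|x|>3n_1$ this uses that $E$ is a polynomial and $|x-y|\ge|x|/4$.

For $f^0,g^0\in\mathcal B_y$, let $\xi^0$ be their secant coefficient. Let $G_{s,t}$ be the solution operator of the linear equation with coefficient $\beta\xi^0$. Apply Lemma \ref{lem:lin}(b,c) with moment order $1/\beta$, which is much larger than $n_0^7$. A union bound gives the following for all $y,f^0,g^0$ and $t\le2$.
\begin{itemize}
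\item[(i)] The solutions started from $f^0_1\pm2e^{-n_0+2|x-y|}$ stay within $Ce^{-n_0+3|x-y|}$ of $f^0$.
\item[(ii)] $G_{s,t}e^{3|\cdot-y|}\le Ce^{4|\cdot-y|}$ for all $s\in k^{-2}\Z\cap[1,t]$.
\item[(iii)] $|G_{1,2}\phi-p_1*\phi|\le C\beta^{1/2}\sup_ze^{-|z|}|\phi(z)|$ on $[-1,1]$, for $\cF_1$-measurable $\phi$.
\end{itemize}
Let $f,g$ be relevant, with secant coefficient $\xi$, and let $f^0,g^0\in\mathcal B_y$ correspond to them. Comparison, (i) and $(H_\gamma)$ give
\begin{equation}\label{coef}
|\xi_t(x)-\xi^0_t(x)|\le C_3n_0^{-\gamma}e^{|x-y|}\qquad(1\le t\le2,\ x\in\R).
\end{equation}
Indeed, use the modulus of $\sigma'$ when $|x-y|\le n_0/6$, and $|\sigma'|\le1$ otherwise.

\emph{Step 3: a forced equation.} Take any $f,g\in\mathcal A$, any $y$, any $f^0,g^0\in\mathcal B_y$, and any $\lambda\in\{2^i\varepsilon:0\le i\le2n_1\}$. There are at most $\exp(3n_1^7)\le e^{k/2}$ choices. Put $\Theta=C_3n_0^{-\gamma}\lambda e^{|y|}$. Let $F$ be $(\xi-\xi^0)(f-g)$ truncated at $\pm\Theta e^{2|x-y|}$, and let $z$ solve
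\[
\partial_tz=\tfrac12\partial_x^2z+\beta(\xi^0z+F)\dot W,\qquad z_1=0 .
\]
Cut $[1,2]$ into $k^2$ equal intervals. Write $z=\sum_iz^{(i)}$, where $z^{(i)}$ is forced during the $i$th interval only.

When that interval is rescaled to unit length, the noise strength becomes $b=\beta k^{-1/2}$, so $b^2k\le1$. Lemma \ref{lem:lin}(b) therefore gives $|z^{(i)}|\le C\Theta e^{3|x-y|}$ on that interval, except with probability $e^{-k}$. Afterwards $z^{(i)}$ evolves by $G$. Positivity and (ii) then give $|z^{(i)}|\le C\Theta e^{4|x-y|}$ up to time $2$.

Now $k^2n_0^{-\gamma}=O(\beta^9)$. Hence, except with probability $k^2e^{-k/2}$, all choices satisfy
\begin{equation}\label{forced}
|z_t(x)|\le\beta\lambda e^{|y|}\qquad(1\le t\le2,\ |x-y|\le1).
\end{equation}

\emph{Step 4: absorption.} Let $f,g$ be relevant, and put
\[
\bar w=f-g,\qquad \bar D=\sup_xe^{-|x|}|\bar w_1(x)|,\qquad S=\varepsilon+\sup_{t\in[1,2],\,x}e^{-|x|}|\bar w_t(x)| .
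\]
By \eqref{outer}, one of the values of $\lambda$ lies in $[S,2S]$. For this $\lambda$ and the corresponding $f^0,g^0$, \eqref{coef} shows that the truncation in $F$ has no effect.

Stochastic integrals whose integrands agree on an event agree a.s.\ on that event. Applied to the Picard iterates, this gives $z_t=\bar w_t-G_{1,t}\bar w_1$ in the present situation. By positivity and (ii), $|G_{1,t}\bar w_1|\le C\bar De^{|y|}$ on $[y-1,y+1]$.

Use this and \eqref{forced} for $|x|\le2n_1$, and \eqref{outer} for the other $x$. We obtain $S\le3\varepsilon+C\bar D+C\beta S$, and so
\begin{equation}\label{S}
S\le C(\bar D+\varepsilon).
\end{equation}
With $y=0$, \eqref{forced} and (iii) now give $|\bar w_2-p_1*\bar w_1|\le C\beta^{1/2}(\bar D+\varepsilon)$ on $[-1,1]$.

Finally, the pair $f^+,f^-$ that encloses $u$ has $\bar D\le3\varepsilon$. By \eqref{S}, $|u-f^+|\le C\varepsilon e^{|x|}$ during $[1,2]$. Similarly $v$ is this close to a relevant $g^+$. The estimates for $f^+-g^+$ therefore transfer to $u-v$, with an additive error $C\varepsilon\le\exp(-\beta^{-8})$.
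\end{proof}

\section{Proof of Theorem \ref{th:flow}}

We return to $\beta=1$. Let $\mathcal D$ be a countable dense subset of $C_c^\infty(\R)$; then $\mathcal D\cap\cM_m$ is dense in $\cM_m$. Let $\cU_m$ consist of $0$ and the solutions $u^{s,f}$ with $s\in[0,m]$ dyadic and $f\in\mathcal D\cap\cM_m$. We show that $u^{s,f}$ is a.s.\ uniformly continuous in $(s,f)$. Fix $m$. Constants may depend on $m$, and times are restricted to $[0,m+1]$.

\emph{Step 1: a single time step.} For a function $g$ define
\begin{gather*}
g_j^*(x)=\sup_ze^{-2^{j/2}|x-z|}|g(z)|,\qquad \|g\|_y=\int e^{-|x-y|}|g(x)|\,dx,\\
|g|_{y,j}=\|g\|_y+2^{-j/16}\|g_j^*\|_y .
\end{gather*}
The function $\log g_j^*$ is $2^{j/2}$-Lipschitz. For $2^{-j-1}\le\tau\le10\cdot2^{-j}$, the function $(p_\tau*g)^*_j$ is at most a constant times the convolution of $|g|$ with $2^{j/2}\exp(-2^{j/2}|\cdot|)$. For such $\tau$ and for $j'\in\{j,j-1\}$ it follows that
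\begin{equation}\label{norms}
\begin{gathered}
|p_\tau*g|_{y,j'}\le(1+C2^{-j/16})\|g\|_y,\qquad |g_j^*|_{y,j'}\le C2^{j/16}|g|_{y,j},\\
|g(y)|\le g_j^*(y)\le C2^j|g|_{y,j}.
\end{gathered}
\end{equation}

A \emph{step of level $j$} is an interval $[t,t+T]$ with $T=2^{-j}$ and $t\in T\Z$. A solution is \emph{tame} for this step if it is bounded in absolute value by $(2^j+|x|)^{2m+7}$ during $[t-T,t+T]$.

Rescale Proposition \ref{pr:step}, with $\beta=T^{1/4}$ and a larger exponent $m$, around each step and each point of $\sqrt T\,\Z\cap[-8^j,8^j]$. By the Borel--Cantelli lemma, a.s.\ for all large $j$, every difference $w$ of two tame members of $\cU_m$ satisfies
\[
|w_{t+T}-p_T*w_t|\le C2^{-j/8}(w_t)^*_j+e^{-4^j}\qquad\text{on }[-8^j,8^j].
\]
We use tameness outside that interval and apply \eqref{norms}. For $|y|\le4^{j+1}$ and $j'\in\{j,j-1\}$, this gives
\begin{align}
|w_{t+T}-p_T*w_t|_{y,j'}&\le C2^{-j/16}|w_t|_{y,j}+Ce^{-4^j},\label{one}\\
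|w_{t+T}|_{y,j'}&\le(1+C2^{-j/16})|w_t|_{y,j}+Ce^{-4^j},\label{two}\\
\sup_{t\le t'\le t+T}|w_{t'}(y)|&\le C2^j|w_t|_{y,j}+e^{-4^j}.\label{three}
\end{align}

We also need an envelope estimate. Apply Lemma \ref{lem:lin}(b), rescaled and with $k=2^{j/4}$, to the solutions started at time $t$ from $\pm(2^j+|x|)^q$, where $q\in2^{-j}\Z\cap[1,m+4]$. They are bounded during the step by
\[
(1+C2^{-j/8})(1+2^{j/2}|x|)^{2/k}(2^j+|x|)^q .
\]
Comparison and the Borel--Cantelli lemma then give the following, a.s.\ for all large $j$ and all $q\in[1,m+3]$.
\begin{itemize}
\item[(E)] A member of $\cU_m$ that is bounded by $(2^j+|x|)^q$ at the start of a step of level $j$ is bounded by $(2^j+|x|)^{q+2^{-j/16}}$ throughout that step.
\end{itemize}

\emph{Step 2: the initial layer.} Put $t_j=t_j(s)=2^{-j}(\lceil2^js\rceil+4)$. Then $4\le2^j(t_j-s)<5$, and $[t_j,t_{j-1}]$ consists of four or five steps of level $j$. Choose $A$ such that $\|f\|_y\le\frac12A(1+|y|)^m$ for all $f\in\cM_m$ and all $y$. Let
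\[
q_j=m+2+6\sum_{l>j}2^{-l/16},\qquad A_j=A\prod_{l>j}(1+2^{-l/20}).
\]
We claim that there is a random $j_0$ such that, for all $u=u^{s,f}\in\cU_m$ and $j\ge j_0$,
\begin{equation}\label{apriori}
|u_{t_j}(x)|\le(2^j+|x|)^{q_j}\ \text{ for all }x,\qquad |u_{t_j}|_{y,j}\le A_j(1+|y|)^m\ \text{ for }|y|\le4^{j+1}.
\end{equation}
For a given $u$, Lemma \ref{lem:lin}(b) shows that $\sup_x|u_t(x)-f(x)|/(1+|x|)\to0$ a.s.\ as $t\downarrow s$. So \eqref{apriori} holds for all $j$ beyond a point that depends on $u$.

We descend from there. Suppose \eqref{apriori} holds for $j+1$ and $j$. By (E), $u$ is tame for the steps in $[t_j,t_{j-1}]$. Then \eqref{two} with $w=u$ gives the second inequality for $j-1$.

For $|x|\le4^j$, that inequality and \eqref{norms} yield
\[
|u_{t_{j-1}}(x)|\le C2^j(1+|x|)^m\le(2^{j-1}+|x|)^{m+2}.
\]
For $|x|>4^j$, use (E) at most five times, together with $2^j+|x|\le(1+2^{-j})(2^{j-1}+|x|)$. This gives the first inequality for $j-1$. How large $j$ must be for this induction step does not depend on $u$, so the claim is proved.

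Write $u_t-p_{t-s}*f$ as the sum of the one-step errors in \eqref{one}, each transported to time $t$ by the heat semigroup. By \eqref{norms} and \eqref{apriori}, if $j>j_0$ and $t\in2^{-j}\Z\cap[t_j,t_{j-1}]$, then
\begin{equation}\label{layer}
|u_t-p_{t-s}*f|_{y,j}\le C2^{-j/16}(1+|y|)^m\qquad(|y|\le4^j).
\end{equation}

\emph{Step 3: stability.} After time $t_{j_0}$, each $u\in\cU_m$ is enclosed by two of finitely many solutions, namely those started from $\pm(2^{j_0}+|x|)^{m+3}$ at times in $2^{-j_0}\Z$. By Lemma \ref{lem:lin}(b), these are a.s.\ $O((1+|x|)^{m+4})$. Together with \eqref{apriori} and (E), this gives a random $j_2$ with the following property. For $j\ge j_2$, every $u^{s,f}\in\cU_m$ is tame for all steps of level $j$ that begin at or after $t_j(s)$.

Let $u,v\in\cU_m$ start no later than $s$, and let $j>J\ge j_2$. Iterate \eqref{two} from $t_j(s)$ to $t_J(s)$; the product of the factors is bounded. Continue with at most $(m+1)2^J$ steps of level $J$, and finish with \eqref{three}. For $t_J(s)\le t\le m$ and $|y|\le4^J$ we obtain
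\begin{equation}\label{stab}
|u_t(y)-v_t(y)|\le e^{C2^J}\Big(|u_{t_j(s)}-v_{t_j(s)}|_{y,j}+e^{-4^J}\Big).
\end{equation}

\emph{Step 4: the flow.} Let $u=u^{s,f}$ and $v=u^{s',f'}$, with $s-2^{-j}\le s'\le s$. Then \eqref{layer} applies to both at $t_j=t_j(s)$, and so
\[
|u_{t_j}-v_{t_j}|_{y,j}\le C2^{-j/16}(1+|y|)^m+|p_{t_j-s}*f-p_{t_j-s'}*f'|_{y,j}.
\]
For fixed $j$ and bounded $y$, the last term is uniformly small when $(s,f)$ and $(s',f')$ are close in the compact space $[0,m]\times\cM_m$.

In \eqref{stab}, choose first $J$, then $j$, and then the closeness. This shows that $(s,f)\mapsto u_t^{s,f}(y)$ is uniformly continuous, uniformly over bounded $y$ and over $t\le m$ with $t-s$ bounded away from zero. Let $\Phi$ be the continuous extension. The extensions for different $m$ agree, and part 1 holds. The $L^2$ continuity noted after Lemma \ref{lem:lin} identifies $\Phi_{s,\cdot}\mu$ with $u^{s,\mu}$ for each $(s,\mu)$.

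The polynomial bounds of Steps 2 and 3 pass to $\Phi$. In particular, $(s,t,\mu)\mapsto\Phi_{s,t}\mu$ is locally a continuous map into some $\cM_{m'}$. It is therefore enough to check the flow property for $u=u^{s,f}\in\cU_m$ and dyadic $t$.

Choose $g_i\in\mathcal D\cap\cM_{m'}$ that converge vaguely to $u_t$. Since $u$ is continuous and has polynomial growth, $|u_{t_j(t)}-p_{t_j(t)-t}*u_t|_{y,j}\to0$ as $j\to\infty$. Apply \eqref{layer} to $u^{t,g_i}$, and \eqref{stab} to the pair $u,u^{t,g_i}$. As above, $u^{t,g_i}_{t'}\to u_{t'}$ for $t'>t$. Thus $\Phi_{t,t'}u_t=u_{t'}$, which proves part 2.

For part 3, take $v=0$ in \eqref{stab} and let $j\to\infty$. With $4^{J-1}<|y|\le4^J$ we get
\[
|u^{s,f}_t(y)|\le e^{C\sqrt{|y|}}\big(\|f\|_y+e^{-|y|}\big)\qquad\text{for large }|y| .
\]
A compactly supported $\mu$ is a vague limit of functions $f\in\mathcal D$ with uniformly bounded supports and masses. For these, $\|f\|_y\le\mathrm{const}\cdot e^{-|y|}$. This completes the proof. \qed

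\section{Instability under a change of measure}\label{sec:inst}

Let $\sigma$ be given by \eqref{sigma}, and fix $(t_*,x_*)$. Take a large $j_0$ and any $J\ge j_0$. Let $\cK_{j_0,J}$ be the finite set of functions \eqref{data} with $g_j=0$ unless $j_0\le j\le J$. Constants denoted by $C$ do not depend on $f$, $j_0$ or $J$.

For $f\in\cK_{j_0,J}$ put
\[
f^+=f+\delta_J\psi(\cdot-x_J),\qquad u=u^{0,f},\qquad w=u^{0,f^+}-u\ge0 .
\]
Let $\xi$ be the secant coefficient of this pair. For $j_0\le j\le J$ define
\begin{gather*}
s_j=\rho^{-\kappa},\qquad \ell=\rho^{-(1+3\kappa)/2},\qquad n=\Big\lfloor\frac{s_{j-1}-s_j}{2\ell^2}\Big\rfloor\asymp\rho^{1+2\kappa},\\
I_j=[s_j,s_j+n\ell^2],\qquad B_j=[x_j-\ell,x_j+\ell],\qquad \tau_j=\inf\Big\{t\in I_j:\int_{B_j}w_t\ge\delta^3\Big\},\\
A_j=\big\{(t,x)\in I_j\times B_j:\ t<\tau_j,\ \ c/2\le u_t(x)\le2c,\ \ w_t(x)\le\delta^2\big\},
\end{gather*}
with $\inf\varnothing=\infty$. Note that larger $j$ corresponds to earlier times. Put $\theta=u/\delta$. On $A_j$,
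\begin{equation}\label{xi}
|\xi|\le a,\qquad \xi/a=\cos\theta+O(\delta).
\end{equation}

Let $\Lambda$ be an absolute constant, to be fixed in Lemma \ref{lem:amp}, and let $h=\Lambda/(a\ell^2)\le\rho^2$. Define
\[
\zeta^f=\sum_{j=j_0}^J\frac{h_j}{a_j}\,\xi\,\1_{A_j},\qquad L_f=\exp\Big(\int\zeta^f\,dW-\frac12\iint(\zeta^f)^2\Big),\qquad d\Q_f=L_f\,d\P .
\]
The field $\zeta^f$ is predictable, bounded and compactly supported, and $|\zeta^f|\le h$ on $A_j$. By Girsanov's theorem, $d\tilde W=dW-\zeta^fdt\,dx$ is a white noise under $\Q_f$. Under that measure $w$ solves \eqref{lin} with $F=0$ and with potential
\[
V=\xi\zeta^f=\sum_j\Lambda\ell_j^{-2}(\xi/a_j)^2\1_{A_j}\ge0 .
\]

For each $j$ we decompose
\[
u=p_t*f+Y+Z,\qquad Y=\epsilon\int p\,dW,\qquad Z=\int p\,(\sigma(u)-\epsilon)\,dW,
\]
where the integrals are stochastic convolutions. The field $Y$ does not depend on $f$.

Divide $B_j$ into equal \emph{coarse} intervals of length between $\frac12\delta^{2/3}$ and $\delta^{2/3}$. Divide these into equal \emph{fine} intervals of length between $\frac12\delta^{3/2}$ and $\delta^{3/2}$. Let $\bar Z_t(x)$ be the value of $Z_t$ at the left end of the coarse interval that contains $x$. Let $G_j(f)$ be the event that each of
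\[
\iint_{I_j\times B_j}\1_{\{u\notin[c/2,2c]\}},\qquad\iint_{I_j\times B_j}\frac{|Z-\bar Z|}{\delta},\qquad\int_{I_j}\sum_{K\text{ fine}}\Big|\int_Ke^{2i\theta}dx\Big|\,dt
\]
is at most $\delta^{1/10}$.

On $G_j(f)$, the part of $I_j\times B_j$ that precedes $\tau_j$ and lies outside $A_j$ has area at most $2\delta^{1/10}$. This is because, before $\tau_j$, the set $\{x\in B_j:w_t(x)>\delta^2\}$ has length at most $\delta$.

\begin{lemma}\label{lem:good}
$\Q_f(G_j(f))\ge1-C\delta^{1/10}$.
\end{lemma}

\begin{proof}
All norms are taken under $\Q_f$. The drift of $u$ is $\sigma(u)\zeta^f$, which is at most $\sum_i2\epsilon_ih_i\1_{B_i}$ in absolute value. Also $|\sigma(u)|\le2\epsilon+|u-c|$. Hence $\epsilon+\|u-c\|_k$ satisfies \eqref{gron} with $V_*=0$, $B=C\sqrt k$ and
\[
\nu=\epsilon+|f-c|+C\sum_i\epsilon_ih_i\1_{[x_i-1,x_i+1]}.
\]
This function is bounded, and it is $O(c^{3/2})$ within distance $3R$ of $x_j$. Since $e^{-R^2/2}=\delta^{50}$, we get $\|u_t(x)-c\|_k\le C_kc^{3/2}$ for $t\le1$ and $|x-x_j|\le2R$. Taking $k=800$ gives, in that region,
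\begin{equation}\label{range}
\Q_f\{u_t(x)\notin[c/2,2c]\}\le C\delta^4,\qquad \|\sigma(u_t(x))-\epsilon\|_2\le2\delta .
\end{equation}

Substitute $dW=d\tilde W+\zeta^fdt\,dx$ in $Y$ and $Z$, and take $x,x'\in B_j$. Points at distance more than $2R$ from $x_j$ contribute $O(\delta^{10})$ to both fields. This includes all the drifts on $A_i$ for $i\ne j$, since $|x_i-x_j|\ge4\max(R_i,R_j)$.

The drift on $A_j$ contributes spatially Lipschitz functions, with constant $C\epsilon h$ for $Y$ and $C\delta h$ for $Z$. By \eqref{range}, therefore,
\[
\|Z_t(x)-Z_t(x')\|_2\le C\delta\big(|x-x'|^{1/2}+h|x-x'|\big)+C\delta^{10}.
\]
This is at most $C\delta^{5/4}$ when $|x-x'|\le\delta^{2/3}$.

Since $|f'|\le1$, it follows that on a fine interval $K$ the phase $\theta$ differs from $\tilde Y/\delta$ by a term that does not depend on $x$, plus an error that is $O(\delta^{1/4})$ in $L^2$. Here $\tilde Y=\epsilon\int p\,d\tilde W$ is Gaussian, and its increments on $K$ have variance at least $\epsilon^2|x-x'|/C$. Consequently
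\[
\Big\|\frac1{|K|}\int_Ke^{2i\tilde Y_t(x)/\delta}dx\Big\|_2^2\le\frac{C\delta^2}{\epsilon^2|K|}\le C\delta^{2/5}.
\]
Each of the three quantities that define $G_j(f)$ thus has mean $O(\delta^{1/5})$. Markov's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{lem:orth}
Let $f,\hat f\in\cK_{j_0,J}$ have different polynomials $g_j\ne\hat g_j$. On $G_j(f)\cap G_j(\hat f)$,
\[
\Big|\iint_{I_j\times B_j}\zeta^f\zeta^{\hat f}\Big|\le1/\rho .
\]
\end{lemma}

\begin{proof}
Hats denote objects attached to $\hat f$. By \eqref{xi} and the remark on the area outside $A_j$, the left side is at most $h^2(C\delta^{1/10}+X_++X_-)$, where
\[
X_\pm=\int_{I_j}\Big|\int_{B_j}e^{i(\theta\pm\hat\theta)}dx\Big|\,dt .
\]
Put $P_t(x)=(p_t*(g_j-\hat g_j))(x-x_j)$. On $B_j$ we have $p_t*(f-\hat f)=P_t+O(\delta^{10})$, and hence
\[
\theta-\hat\theta=(P+Z-\hat Z)/\delta+O(\delta^9).
\]
The function $P_t$ is a polynomial with the same degree and leading coefficient as $g_j-\hat g_j$. So it is nonconstant, its degree is at most $M$, and its leading coefficient is at least $\delta^{1/10}$ in absolute value. Moreover $|P_t'|,|P_t''|\le1$ on $B_j$. In $\theta-\hat\theta$ we may replace $Z$ and $\hat Z$ by their step approximations, at a cost of $2\delta^{1/10}$ in $X_\pm$.

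For $X_+$, write $\theta+\hat\theta=2\theta-(\theta-\hat\theta)$. After the replacement, $\theta-\hat\theta$ varies by $O(\delta^{1/2})$ on a fine interval. The third condition in $G_j(f)$ then gives $X_+\le C\delta^{1/10}$.

For $X_-$, consider a coarse interval with left end $z$. On it, $P_t/\delta$ is affine with slope $P_t'(z)/\delta$, up to an error $O(\delta^{1/3})$. If $z$ is at distance at least $\rho^{-7}$ from every complex root of $P_t'$, then
\[
|P_t'(z)|\ge\delta^{1/10}\rho^{-7M}\ge\delta^{1/5}.
\]
The mean of $e^{iP_t/\delta}$ over the interval is then $O(\delta^{2/15})$. The remaining coarse intervals have total length at most $4M\rho^{-7}$. Thus $X_-\le C\rho^{-6}$. Since $h^2\le\rho^4$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:amp}
For a suitable $\Lambda$ there is $c_*=c_*(j_0,t_*,x_*)>0$ such that the event
\[
G(f)=\{w_{t_*}(x_*)\ge c_*\}\cap\bigcap_{j=j_0}^JG_j(f)
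\]
has $\Q_f(G(f))\to1$ as $j_0\to\infty$, uniformly in $J$ and $f$.
\end{lemma}

\begin{proof}
We work under $\Q_f$.

\emph{Transport.} Let $\tau$ be a stopping time with $\tau<t'\le\tau+1$, suppose that $V=0$ during $[\tau,t']$, and let $B,B'$ be intervals. By comparison, $w$ dominates the solution of the same linear equation started from $w_\tau\1_B$. Lemma \ref{lem:lin}(a) with $k=8$ gives
\begin{equation}\label{transport}
\int_{B'}w_{t'}\ge\frac12\int_{B'}p_{t'-\tau}*(w_\tau\1_B),
\end{equation}
except with conditional probability $C(t'-\tau)^2$. The same holds with a point value in place of $\int_{B'}$.

Apply this from time $0$ to $s_J$. For $j<J$, apply it from $\tau_{j+1}$ to $s_j$, on the event that $\tau_{j+1}<\infty$. In the latter case the distance is $O(\sqrt\rho)$ and the duration is comparable to $\rho^{-\kappa}$. In both cases,
\begin{equation}\label{input}
\int_{B_j}w_{s_j}\ge\exp(-C\rho^{1+\kappa}),
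\end{equation}
except with probability $C\rho^{-2\kappa}$.

\emph{Amplification.} Divide $I_j$ into $n$ intervals of length $\ell^2$. Rescale one of them, together with $B_j$, to $[0,1]\times B$ with $B=[-1,1]$. The noise strength becomes at most $\ell^{1/2}$, and $0\le V\le\Lambda$.

Suppose that $G_j(f)$ occurs and that $\tau_j$ does not precede the end of this interval. Then \eqref{xi} and the identity $\cos^2\theta=\frac12+\frac12\cos2\theta$ give
\[
\int_{1/2}^1\int_BV\ge\Lambda/4 .
\]
Let $m_0=\int_Bw_0$. Let $\tilde w\le w$ solve the same linear equation from $w_0\1_B$, with stochastic part $N$, and put $H_t=p_t*(w_0\1_B)$. Since $V\tilde w\ge0$, we have $\tilde w\ge H-|N|$.

On $[\frac12,1]\times B$ we have $H\ge\alpha m_0$ and $p_{1-t}*\1_B\ge\alpha$, for an absolute constant $\alpha>0$. The mild equation therefore yields
\[
\int_Bw_1\ge\alpha\int_{1/2}^1\int_BV\tilde w-\int_B|N_1|\ge\frac{\alpha^2\Lambda}4m_0-X,
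\]
where $X=\Lambda\int_{1/2}^1\int_B|N|+\int_B|N_1|$. Fix $\Lambda=12/\alpha^2$. By Lemma \ref{lem:lin}(a) with $k=16$, the event $\{X>m_0\}$ has probability at most $C\ell^8\le C\rho^{-4}$. Off that event the mass in $B_j$ at least doubles.

Now $n\le\rho^2$, and $2^n\exp(-C\rho^{1+\kappa})>\delta^3$. So $G_j(f)$ and \eqref{input} force $\tau_j<\infty$, except with probability $C\rho^{-2}$.

\emph{Conclusion.} We descend from $j=J$ to $j=j_0$, using Lemma \ref{lem:good}. All the events $G_j(f)$ occur and $\tau_{j_0}<\infty$, except with probability
\[
C\sum_{j\ge j_0}\big(\rho_j^{-2\kappa}+\delta_j^{1/10}\big).
\]
After $\tau_{j_0}$ the potential vanishes. Use \eqref{transport} to carry mass to $[x_*-1,x_*+1]$ at time $s_{j_0-1}$. Then use it on $j_0$ equal subintervals of $[s_{j_0-1},t_*]$, ending with the point value at $x_*$. This fails with probability $O(\rho_{j_0}^{-2\kappa}+t_*^2/j_0)$. Otherwise it gives a positive lower bound $c_*$ that does not depend on $J$ or $f$.
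\end{proof}

\section{Proof of Theorem \ref{th:noflow}}\label{sec:last}

We apply the second moment method, under $\P$, to
\[
\mathcal Z=\frac1{|\cK_{j_0,J}|}\sum_{f\in\cK_{j_0,J}}L_f\1_{G(f)} .
\]
By Lemma \ref{lem:amp}, $\E\mathcal Z\to1$ as $j_0\to\infty$, uniformly in $J$.

The product $L_fL_{\hat f}$ equals $\exp(\iint\zeta^f\zeta^{\hat f})$ times the Girsanov density of $\zeta^f+\zeta^{\hat f}$, and that density has mean one. On $G(f)\cap G(\hat f)$, Lemma \ref{lem:orth} bounds the $j$th part of $\iint\zeta^f\zeta^{\hat f}$ by $1/\rho$ whenever $g_j\ne\hat g_j$. In every case that part is at most
\[
2\ell h^2=2\Lambda^2\rho^{\,2\gamma+3/2+9\kappa/2}.
\]
When $f$ and $\hat f$ are independent and uniform on $\cK_{j_0,J}$, the events $\{g_j=\hat g_j\}$ are independent and have probabilities $1/|\mathcal G_j|$. By \eqref{card},
\[
\E\mathcal Z^2\le\prod_{j\ge j_0}\Big[e^{1/\rho_j}+\exp\Big(2\Lambda^2\rho_j^{\,2\gamma+3/2+9\kappa/2}-\tfrac1{40}\rho_j^{\,2-\kappa}\Big)\Big].
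\]
Our choice of $\kappa$ gives $2\gamma+\frac32+\frac92\kappa<2-\kappa$. This is where $\gamma<\frac14$ is used. The product therefore tends to $1$ as $j_0\to\infty$. Hence
\[
\P\{\mathcal Z>0\}\ge(\E\mathcal Z)^2/\E\mathcal Z^2\to1,
\]
uniformly in $J$.

Given $\eta>0$, fix $j_0$ so that this probability exceeds $1-\eta$ for every $J\ge j_0$. By Fatou's lemma, with probability at least $1-\eta$ there are infinitely many $J$ for which some $f\in\cK_{j_0,J}$ satisfies
\[
u^{0,f^+}_{t_*}(x_*)-u^{0,f}_{t_*}(x_*)\ge c_* .
\]
The constant $c_*$ does not depend on $J$. On the other hand, $f^+-f=\delta_J\psi(\cdot-x_J)$ tends to zero in the Schwartz space as $J\to\infty$.

Any version of the solution agrees a.s.\ with $u^{0,f}$ on the countable set of initial functions involved. So, with probability at least $1-\eta$, that version is not uniformly continuous on $\cK$. Since $\cK$ is compact, it is then not continuous on $\cK$. As $\eta$ is arbitrary, Theorem \ref{th:noflow} is proved, and with it Theorem \ref{th:intro}. \qed

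\end{document}
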